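\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\cH{\mathcal{H}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\sP{\mathsf{P}}
\def\eps{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\title{Optimal Uniform-in-Time Convergence of the Spherical Brownian Motion Particle System for the Landau Equation,\\ from Hard to Coulomb Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
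We prove that the spherical Brownian motion (SBM) particle scheme converges to the homogeneous Landau equation in $\R^3$ for every potential $-3\le\gamma\le1$, including the Coulomb potential. For smooth initial densities lying between two Gaussians, the relative entropy of the law of the $N$ particles with respect to the tensorized Landau solution is at most $C(1+N\tau^2)$. The bound is uniform in time and requires no relation between $N$ and the step size $\tau$. Neither of its two terms can be improved in general. It yields a mean squared Wasserstein error $O(N^{-2/3}+\tau^2)$, whereas the known bound, $O(N^{-1/2}+\tau^2)$, is restricted to Maxwell molecules and to bounded time intervals. Letting $\tau\to0$ gives the optimal uniform-in-time rate $1/N$ for the normalized relative entropy of Kac's system. The proof propagates an $L^p$ norm of the density ratio with a decreasing exponent, and it uses an inequality for products over a random perfect matching.
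\end{abstract}

\section{Introduction}

Collisions in a spatially homogeneous plasma are described by the Landau equation
\begin{equation}\label{eq:landau}
\partial_t f=\nabla_v\cdot\int_{\R^3}A(v-w)\bigl(f(w)\nabla f(v)-f(v)\nabla f(w)\bigr)\dd w,
\qquad A(z)=|z|^\gamma\bigl(|z|^2I-z\otimes z\bigr),
\end{equation}
with $-3\le\gamma\le1$. The physical case is the Coulomb potential $\gamma=-3$, and $\gamma=0$ corresponds to Maxwell molecules. Global smooth solutions exist in the whole range \cite{GS}.

A standard way to simulate \eqref{eq:landau} is to pair the particles at random and to deflect the relative velocity of each pair \cite{TA,BN}. The SBM scheme of Du, Li, Xie and Yu \cite{DLXY} is a method of this kind. Given an even number $N$, a step size $\tau$ and independent velocities $V_0^1,\dots,V_0^N$ with law $f_0$, one repeats the following step.
\begin{enumerate}
\item Draw a uniform perfect matching $\theta$ of $\{1,\dots,N\}$.
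\item For each pair $\{i,j\}\in\theta$ independently, keep $V^i+V^j$ and $|V^i-V^j|$ fixed. Let the direction of $V^i-V^j$ follow a standard Brownian motion on $\mathbb S^2$ for the time $8|V^i-V^j|^\gamma\tau$.
\end{enumerate}
A step costs $O(N)$ operations and conserves momentum and energy exactly. We write $t_k=k\tau$, we let $F_k$ be the joint density of $(V_k^1,\dots,V_k^N)$, and we put $f_k^N=N^{-1}\sum_i\delta_{V_k^i}$.

Carrillo, Huang and Li \cite{CHL} recently analysed this scheme for $\gamma=0$. In dimension three they obtained
\begin{equation}\label{eq:CHL}
\max_{t_k\le T}\E W_p^2\bigl(f_k^N,f(t_k)\bigr)\le C_T\bigl(N^{-1/2}+\tau^2\bigr)
\end{equation}
for $p=1$, and for $p=2$ if $f(t)$ satisfies a uniform log-Sobolev inequality. Their argument represents a collision by a rotation whose law does not depend on the velocities, which is possible only when $\gamma=0$. Relative entropy estimates for related schemes with regular kernels are proved in \cite{DL,HJL}.

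As $\tau\to0$ the scheme becomes Kac's conservative diffusion, in which all pairs interact. For that system, Wasserstein rates with $\gamma\ge0$ are due to Fournier and Guillin \cite{FG17}, and qualitative convergence for the Coulomb potential is due to Feng and Wang \cite{FW1} and to Tabary \cite{Tab}. The best known bounds on the relative entropy divided by $N$ are as follows. For $\gamma=0$, Feng, Liu and Wang \cite{FLW} obtained $C_\epsilon N^{-1/2+\epsilon}$ uniformly in time. For $\gamma=-3$, Feng and Wang \cite{FW2} obtained $CN^{-1}\exp(Ct\sqrt{\log N})$ at time $t$, and $C\exp(-c(\log N)^{1/5})$ uniformly in time.

Our main result, Theorem~\ref{thm:main}, states that for every $\gamma\in[-3,1]$
\[
\sup_{k\ge0}\ \frac1N\,\cH\bigl(F_k\mid f(t_k)^{\otimes N}\bigr)\le C\Bigl(\frac1N+\tau^2\Bigr).
\]
It extends \eqref{eq:CHL} to all potentials and all times, and it replaces $N^{-1/2}$ by the optimal $N^{-2/3}$. For Kac's system it replaces the bounds of \cite{FLW,FW2} by the optimal $C/N$.

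These gains come with some restrictions. We work in dimension three, with smooth data that have Gaussian bounds from above and below. In contrast, the large particle limit in \cite[Theorem~2.1]{CHL} needs only a moment of order larger than four, in any dimension, and the entropy estimates in \cite{CHL,FLW,FW2} use two or three derivatives of $f_0$. Our $W_2$ bound keeps the log-Sobolev hypothesis of \cite{CHL}. We prove that the term $1/N$ is sharp for every $\gamma$, and that the term $\tau^2$ is sharp for $\gamma=0$.

The general framework is the relative entropy method of Jabin and Wang \cite{JW}. The dissipation is used against the Coulomb singularity in \cite{FW2} as well, in a different way. That paper also passes through the Maxwellian at large times, as we do. Other borrowed ideas are credited where they are used.

Section~\ref{sec:setup} fixes the notation and states the results. Section~\ref{sec:moments} bounds the moments of the particle system, and Section~\ref{sec:entropy} proves the main theorem. Section~\ref{sec:cons} contains the proofs of its consequences and of its sharpness. The estimates on the Landau solution are proved in the appendix.

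\section{Setup, notations and main results}\label{sec:setup}

Let $\br v=(1+|v|^2)^{1/2}$, and let $\mu$ be the standard Gaussian density on $\R^3$. Positive constants $C,c$ may depend on $\gamma$, on $f_0$ and on the exponents at hand, but never on $N$, $\tau$ or time. We write $W_p$ for the Wasserstein distance of order $p$ and $\cH(F\mid G)=\int F\log(F/G)$ for the relative entropy. We shall use the inequality
\begin{equation}\label{eq:DV}
\int\phi F\le\cH(F\mid G)+\log\int e^\phi G .
\end{equation}

\subsection{The pair semigroup}

For $Y=(v,w)\in\R^6$ put
\[
\bar v=\frac{v+w}2,\qquad\rho=|v-w|,\qquad e=\frac{v-w}\rho,\qquad\br Y=(1+|v|^2+|w|^2)^{1/2}.
\]
Fixing $(\bar v,\rho)$ defines a \emph{collision sphere}, on which $\br Y$ and $\mu\otimes\mu$ are constant. For a function of $Y$, the symbols $\|\cdot\|_\infty$ and $\osc$ refer to the collision sphere through $Y$. The pair generator and its semigroup are
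\[
L=(\nabla_v-\nabla_w)\cdot A(v-w)(\nabla_v-\nabla_w)=4\rho^\gamma\Delta_e,\qquad
T_\tau=e^{\tau L}=e^{s\Delta_e},\qquad s:=4\rho^\gamma\tau .
\]
Equation \eqref{eq:landau} reads $\partial_tf=\int L(f\otimes f)\dd w$. Since $T_\tau$ is symmetric for Lebesgue measure,
\[
F_{k+1}=\sP F_k,\qquad\sP=\E_\theta\prod_{\{i,j\}\in\theta}T_\tau^{ij},
\]
where $T^{ij}_\tau$ acts on $(v_i,v_j)$.

The function $(\varphi\oplus\varphi)(Y)=\varphi(v)+\varphi(w)$ is even in $v-w$, so its gradient in $v-w$ vanishes when $v=w$. Hence, if $j\ge1$, $n\ge0$ and $|\nabla^l\varphi|\le K\br v^n$ for $2\le l\le\max(2,j)$, then
\begin{equation}\label{eq:even}
|\nabla_e^j(\varphi\oplus\varphi)|\le CK\rho^2\br Y^{n+(j-2)_+}.
\end{equation}

The next lemma is a form of Davies' weighted estimate \cite{Davies}. It involves only the first derivative of the weight, and this is how it removes the singularity at $\rho=0$.

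\begin{lemma}\label{lem:davies}
Let $1<p\le2$, $U\in C^1(\mathbb S^2)$ and $h\ge0$. Then
\[
\int(e^{s\Delta}h)^pe^{(1-p)U}\le\exp\Bigl(\frac{p-1}2\,s\|\nabla U\|_\infty^2\Bigr)\int h^pe^{(1-p)U}.
\]
\end{lemma}

\begin{proof}
Put $h_s=e^{s\Delta}h$. The derivative in $s$ of the left-hand side is
\[
-p(p-1)\int h_s^pe^{(1-p)U}\bigl(|\nabla\log h_s|^2-\nabla\log h_s\cdot\nabla U\bigr)
\le\frac{p(p-1)}4\|\nabla U\|_\infty^2\int h_s^pe^{(1-p)U}.\qedhere
\]
\end{proof}

\subsection{The Landau solution}

\begin{assumption}\label{ass}
The probability density $f_0$ is smooth, with $\int vf_0=0$ and $\int|v|^2f_0=3$. For some $K$ it satisfies $K^{-1}e^{-K|v|^2}\le f_0\le Ke^{-|v|^2/K}$. Each derivative of $\log f_0$ has at most polynomial growth.
\end{assumption}

The values of the mean and the energy are only a normalization. Up to this normalization, every finite mixture of nondegenerate Gaussians is admissible. The following proposition is proved in Appendix~\ref{app}.

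\begin{proposition}\label{prop:pde}
Let $\gamma\in[-3,1]$, let $f$ be the solution of \eqref{eq:landau} with $f_0$ as in Assumption~\ref{ass}, and put $u=\log(f/\mu)$. There are $C$ and $m$ such that, for all $t\ge0$ and $v\in\R^3$,
\begin{gather}
C^{-1}e^{-C|v|^2}\le f(t,v)\le Ce^{-|v|^2/C},\qquad\|f(t)-\mu\|_{L^1}\le Ce^{-t^{1/3}},\label{eq:gauss}\\
|\partial_t^i\nabla^ju(t,v)|\le C(1+t)^{-3}\br v^m\qquad\text{for }i+j\le6.\label{eq:logder}
\end{gather}
\end{proposition}

\subsection{Main results}

From now on $\gamma\in[-3,1]$, Assumption~\ref{ass} holds, $N\ge2$ is even and $0<\tau\le1$. We put
\[
G_k=f(t_k)^{\otimes N},\qquad\eps=\frac1N+\tau^2 .
\]

\begin{theorem}\label{thm:main}
There is a constant $C$, depending only on $\gamma$ and $f_0$, such that
\[
\sup_{k\ge0}\cH(F_k\mid G_k)\le C(1+N\tau^2).
\]
\end{theorem}

\begin{corollary}\label{cor:W}
The following bounds hold for all $k\ge0$.
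\begin{enumerate}
\item[(a)] The $j$-particle marginal satisfies $\cH(F_k^{(j)}\mid f(t_k)^{\otimes j})\le Cj\eps$. The mean field scheme $f_{k+1}=\int T_\tau(f_k\otimes f_k)\dd w$ satisfies $\cH(f_k\mid f(t_k))\le C\tau^2$.
\item[(b)] If $|\varphi|\le\br v$, then $\E\bigl|\int\varphi\dd f_k^N-\int\varphi f(t_k)\bigr|^2\le C\eps$.
\item[(c)] One has $\E W_1^2(f_k^N,f(t_k))\le C(N^{-2/3}+\tau^2)$.
\item[(d)] If $f(t_k)$ satisfies a log-Sobolev inequality, then $\E W_2^2(f_k^N,f(t_k))\le C(N^{-2/3}+\tau^2)$, where $C$ also depends on the log-Sobolev constant.
\end{enumerate}
\end{corollary}

The rate $N^{-2/3}$ is optimal. Indeed $f(t)$ is bounded, so its $W_1$ distance to any measure with $N$ atoms is at least $cN^{-1/3}$.

Kac's system is governed by $\partial_tF=N^{-1}\sum_{i<j}L_{ij}F$ with $F(0)=f_0^{\otimes N}$. We take the solution $F^{\rm Kac}$ given by the semigroup on $L^2(\R^{3N})$ that is associated with the sum of the Dirichlet forms of the operators $N^{-1}L_{ij}$.

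\begin{corollary}\label{cor:kac}
One has $\sup_{t\ge0}\cH\bigl(F^{\rm Kac}(t)\mid f(t)^{\otimes N}\bigr)\le C$.
\end{corollary}

\begin{proposition}\label{prop:sharp}
Suppose that the covariance matrix $\Sigma_0$ of $f_0$ is not the identity. For every $\gamma$, $N$ and $\tau$, the suprema in Theorem~\ref{thm:main} and Corollary~\ref{cor:kac} are at least $-\frac12\log\det\Sigma_0>0$. If $\gamma=0$, then $\sup_k\cH(F_k\mid G_k)\ge c(1+N\tau^2)$.
\end{proposition}

Here is an outline of the proof of Theorem~\ref{thm:main}. One step of the scheme contracts a weighted $L^p$ norm, provided that the reference $G_k$ is replaced by an explicit function $\widehat G$. The ratio $\widehat G/G_{k+1}$ is an average over matchings of a product over pairs. We bound its logarithm by a $U$-statistic that is nearly degenerate. This statistic has an exponential moment on the configurations that have bounded moments and no dense cluster. On such configurations we can return from $\widehat G$ to $G_{k+1}$ by lowering $p$ slightly, as in proofs of hypercontractivity. The decrements of $p$ are summable because $f(t)\to\mu$. On the other configurations we remove mass at a rate that is polynomial in $N$, and the total mass removed is negligible.

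\section{Moments of the particle system}\label{sec:moments}

Put $M_m=N^{-1}\sum_i\br{v_i}^m$, and let $M_m(k)$ be its value at step $k$. We say that an event holds \emph{with overwhelming probability} (w.o.p.) if, for every $A$, it fails with probability at most $C_AN^{-A}$, uniformly for $\tau\le1$ and $t_k\le(\log N)^4$. Conservation of energy gives
\begin{equation}\label{eq:crude}
M_m(k)\le(NM_2(0))^{m/2}\qquad(m\ge2).
\end{equation}
Hence the failure of such an event contributes $O(N^{-A})$ to the expectation of any polynomial in $N$ and the moments.

\begin{proposition}\label{prop:moments}
For every $m\ge2$ there is $K_m$ such that $M_m(k)\le K_m(1+t_k)$ w.o.p.
\end{proposition}

\subsection{One collision and one matching}

Fix $m>2$ and $\lambda\ge1$, and put $\Xi(Y)=\br v^m+\br w^m$ and $q=\rho^2\br Y^{m-2}$. We call a pair \emph{close} if $\gamma<-2$, $\rho<1$ and $q\le\lambda$. This property depends only on the collision sphere. For a collision $Y\to Y'$ define
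\[
\xi=\Xi(Y')-\Xi(Y),\qquad\Gamma=\min\bigl\{s\|\nabla_e\Xi\|_\infty^2/\lambda,\ \osc\Xi\bigr\},\qquad
\zeta=\begin{cases}\Gamma&\text{if the pair is close},\\ \xi&\text{otherwise}.\end{cases}
\]

\begin{lemma}\label{lem:povzner}
Given $Y$, one has $\|\zeta\|_{L^p}\le C_p\sqrt\tau\br Y^{m+\gamma/2}$ for all $p<\infty$. Moreover $\E\zeta\le\tau\beta(v,w)+\tau\beta(w,v)$, where
\[
\beta(v,w)=\omega(v)\br v^m\Bigl(-c+C\frac{\br w^2}{\br v}+C\one_{\gamma<-2}\frac{\br w^{m/2}}{\sqrt\lambda}\Bigr),\qquad\omega(v)=\min\{\br v^\gamma,\tau^{-1}\}.
\]
The constants do not depend on $\lambda$.
\end{lemma}

\begin{proof}
By \eqref{eq:even}, $|\nabla_e\Xi|+|\Delta_e\Xi|+\osc\Xi\le Cq$. The direction $e$ moves by $O(\sqrt s)$ in $L^p$, so $\|\xi\|_{L^p}\le C_p\sqrt s\,q$. For a close pair, bounding the minimum by the geometric mean gives $\Gamma\le C\sqrt s\,q$. The first claim follows, since $\sqrt s\,q\le C\sqrt\tau\br Y^{m+\gamma/2}$.

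For the second claim assume $|w|\le|v|$. We take the constant $C$ in $\beta$ large, so that $\beta(w,v)\ge0$. Write $\Xi=E^{m/2}\phi(y)$, where
\[
E=\tfrac12(\br v^2+\br w^2),\qquad y=\rho\,\bar v\cdot e/E,\qquad\phi(y)=(1+y)^{m/2}+(1-y)^{m/2}.
\]
With $y_0=\rho|\bar v|/E<1$ we have
\[
\Delta_e\phi=(y_0^2-y^2)\phi''-2y\phi'\le(1-y^2)\phi''-2y\phi'.
\]
The last function is continuous on $[-1,1]$ and negative at $\pm1$. The function $\chi=\phi(1)-\phi$ is comparable to $1-y^2=\br v^2\br w^2/E^2$. Thus $\Delta_e\chi\ge a-b\chi$ for some $a,b>0$ depending only on $m$, and therefore
\[
(T_\tau-1)\Xi\le-(1-e^{-bs})E^{m/2}(a/b-\chi).
\]
Fix a small $\epsilon>0$. If $\br w\le\epsilon\br v$, then $\chi\le a/(2b)$, and $\rho$ is comparable to $\br v$. The pair is not close, and $\E\zeta\le-c\tau\omega(v)\br v^m$.

Now let $\br w>\epsilon\br v$. We have $|(T_\tau-1)\Xi|\le C\min(s,1)q$. If $\gamma\ge-2$ or $\rho\ge1$, this is at most
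\[
C\tau\omega(v)\br v^{m+1}\le C\epsilon^{-2}\tau\omega(v)\br v^{m-1}\br w^2 .
\]
In the remaining case $\gamma<-2$ and $\rho<1$. Then $\E\zeta\le C\tau\rho^{-1}\br Y^{m-2}$ when $q>\lambda$, and $\zeta\le C\tau\rho\br Y^{2m-4}/\lambda$ when $q\le\lambda$. In both situations
\[
\E\zeta\le C\tau\lambda^{-1/2}\br Y^{3(m-2)/2}\le C\tau\lambda^{-1/2}\omega(v)\br v^m\br w^{m/2},
\]
because $\omega(v)\ge\br v^{-3}$. When $\br w>\epsilon\br v$, the term $-c$ in $\beta$ is absorbed by enlarging $C$.
\end{proof}

\begin{lemma}\label{lem:azuma}
Let $x_{ij}=x_{ji}$ satisfy $|x_{ij}|\le h_i+h_j$ with $h_i\ge0$, and put $X=\sum_{\{i,j\}\in\theta}x_{ij}$. Then $\|X-\E X\|_{L^p}\le C_p(\sum_ih_i^2)^{1/2}$.
\end{lemma}

\begin{proof}
Order the labels so that $h_1\ge h_2\ge\cdots$. At stage $l$, reveal the partner of the smallest unmatched label, which is at least $l$. Two choices $j,j'$ of this partner lead to sets of matchings that correspond under the transposition $(j\,j')$. This transposition changes $X$ by at most $8h_l$. The Azuma--Hoeffding inequality gives the result.
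\end{proof}

\subsection{Proof of Proposition~\ref{prop:moments}}

Clearly $M_2(k)=M_2(0)\le5$ and $M_m(0)\le C$ w.o.p. Fix $m>2$ and $n$ with $t_n\le(\log N)^4$. Let $\cF_k$ be the history up to step $k$. Let $D_k$ be $N^{-1}$ times the sum of $\zeta$ over the pairs that collide between steps $k$ and $k+1$. Let $S_n$ be the sum of $(\xi-\Gamma)/\lambda$ over all close collisions before step $n$. Then
\begin{equation}\label{eq:decomp}
M_m(n)=M_m(0)+\frac\lambda NS_n+\sum_{k<n}\E[D_k\mid\cF_k]+X_n,\qquad X_n:=\sum_{k<n}\bigl(D_k-\E[D_k\mid\cF_k]\bigr).
\end{equation}

\emph{Close collisions.} We use a Feynman--Kac bound, as in the superexponential estimates of \cite{KOV}. On a close sphere, the operator
\[
h\mapsto e^{(\Xi-\Gamma)/\lambda}\,T_\tau(e^{-\Xi/\lambda}h)
\]
is a contraction of $L^2$. This follows from Lemma~\ref{lem:davies} with $p=2$ and $U=-2\Xi/\lambda$, together with the trivial bound in terms of $\osc\Xi$. On the other spheres $T_\tau$ is a contraction. The density of the measure $\E[e^{S_n};(V_n^i)_i\in\cdot\,]$ is obtained from $f_0^{\otimes N}$ by applying averages of products of these operators. Its $L^2$ norm is therefore at most $\|f_0\|_{L^2}^N$. The set $\{M_2\le5\}$ has volume at most $C^N$, so $\E[e^{S_n};M_2\le5]\le C^N$. Hence
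\begin{equation}\label{eq:Sn}
S_n\le C_0N\quad\text{w.o.p., with $C_0$ independent of $\lambda$.}
\end{equation}

\emph{Drift.} The partner of each particle is uniform among the others, so Lemma~\ref{lem:povzner} gives
\[
\E[D_k\mid\cF_k]\le\frac\tau N\sum_i\omega(V_k^i)\br{V_k^i}^m\Bigl(-c+\frac{CM_2}{\br{V_k^i}}+C\one_{\gamma<-2}\frac{M_{m/2}(k)}{\sqrt\lambda}\Bigr).
\]
If the last term in the bracket is at most $c/2$, only the particles with $\br{V_k^i}\le CM_2$ contribute positively. Thus, for some $c_0>0$,
\begin{equation}\label{eq:drift}
\E[D_k\mid\cF_k]\le C\tau M_2^{m+1}\qquad\text{if }\gamma\ge-2\text{ or }M_{m/2}(k)^2\le c_0\lambda .
\end{equation}

\emph{Martingale.} Given $\cF_k$ and the matching, the collisions are independent. We apply the Marcinkiewicz--Zygmund inequality to them, and Lemma~\ref{lem:azuma} to their conditional means, with $h_i=C\sqrt\tau\br{V_k^i}^{m+\gamma/2}$. The inequalities of Burkholder and Minkowski then give, for $p\ge2$,
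\begin{equation}\label{eq:mart}
\|X_n\|_{L^p}^2\le\frac{C_p\tau}N\sum_{k<n}\|M_{2m+\gamma}(k)\|_{L^{p/2}}.
\end{equation}

\emph{Conclusion for $\gamma\ge-2$.} Here $S_n=0$. Taking expectations in \eqref{eq:decomp} gives $\E M_m(k)\le C_m(1+t_k)$ for every $m$. By Jensen's inequality and \eqref{eq:mart}, $\|X_n\|_{L^p}\le C_pN^{-1/2}(1+t_n)$ for every $p$. So $X_n\le1$ w.o.p., and the claim follows from \eqref{eq:decomp} and \eqref{eq:drift}.

\emph{Conclusion for $\gamma<-2$.} We argue by induction over $m=2,\frac52,3,\dots$, and assume the claim for $m'=m-\frac12$. Since $\max_i\br{v_i}^{m'}\le NM_{m'}$,
\[
M_{2m+\gamma}\le M_{2m'-1}\le N^{1-1/m'}M_{m'}^2 .
\]
So \eqref{eq:mart} gives $\|X_n\|_{L^p}\le C_pN^{-1/(2m')}(1+t_n)^{3/2}$, and $X_n\le1$ w.o.p. Next, for each $k<n$,
\[
M_{m/2}(k)^2\le M_2M_{m-2}(k)\le5K_{m'}(1+t_n)\quad\text{w.o.p.}
\]
Take $\lambda=1+5K_{m'}(1+t_n)/c_0$. Then \eqref{eq:drift} gives $\E[D_k\mid\cF_k]\le C\tau$ w.o.p. On the exceptional event, this drift is at most $\tau$ times a polynomial in $N$ and $M_2$. By Markov's inequality, the exceptional terms add up to at most $1$ w.o.p. Now \eqref{eq:decomp} and \eqref{eq:Sn} give $M_m(n)\le C(1+t_n)$ w.o.p. \qed

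\section{Entropic convergence of the scheme to the Landau equation}\label{sec:entropy}

Since $F_k\le\|f_0\|_{L^\infty}^N$, the lower bound in \eqref{eq:gauss} gives
\begin{equation}\label{eq:trivial}
\log(F_k/G_k)\le CNM_2 .
\end{equation}
Hence $\cH(F_k\mid G_k)\le CN$, and we may assume that $\eps$ is smaller than any fixed constant. Let $n_*$ be the first index such that $t_{n_*}\ge(2\log(1/\eps))^3$. Then $t_{n_*}\le(\log N)^4$. For a step $k<n_*$ we write
\[
f=f(t_k),\qquad g=f(t_{k+1}),\qquad U=u(t_k)\oplus u(t_k),\qquad\delta=(1+t_k)^{-3}.
\]
Since $\eps\ge\tau^2$, we have $\tau\le\delta$. We use two length scales,
\[
r=N^{-1/3},\qquad r_1=(N^{-1}+\tau)^{1/3}.
\]
Define a pair reference function and its $N$-particle version by
\[
\widehat g=\begin{cases}T_\tau(f\otimes f)&\text{if }\rho>r,\\ (f\otimes f)\exp\bigl(\frac s2\|\nabla_eU\|_\infty^2\bigr)&\text{if }\rho\le r,\end{cases}
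\qquad\quad\widehat G=\E_\theta\prod_{\{i,j\}\in\theta}\widehat g(v_i,v_j).
\]

\begin{lemma}\label{lem:contr}
For $1<p\le2$ and $h\ge0$ on $\R^{3N}$, one has $\int(\sP h)^p\,\widehat G^{1-p}\le\int h^pG_k^{1-p}$.
\end{lemma}

\begin{proof}
On each collision sphere, $\int(T_\tau h)^p\widehat g^{1-p}\dd e\le\int h^p(f\otimes f)^{1-p}\dd e$. This follows from H\"older's inequality when $\rho>r$, and from Lemma~\ref{lem:davies} when $\rho\le r$. Apply it successively to the pairs of a fixed matching. Then average over the matching, using the joint convexity of $(a,b)\mapsto a^pb^{1-p}$.
\end{proof}

The cost of replacing $\widehat G$ by $G_{k+1}$, and the amount of clustering in a configuration, are measured by
\[
\Psi=\log\frac{\widehat G}{G_{k+1}},\qquad J=\binom N2^{-1}\sum_{i<j}\bigl(|v_i-v_j|+r_1\bigr)^{-5/2}.
\]
The next proposition is proved in Section~\ref{sec:local}.

\begin{proposition}\label{prop:step}
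There are $m\ge2$ and $C$ with the following property. For each $k<n_*$ there is a function $Z\ge0$ on $\R^{3N}$ such that $\int e^ZG_{k+1}\le2$ and
\[
\Psi\le C\delta\tau\,(J+M_m)\min\{N,\ N\eps+Z\}.
\]
\end{proposition}

\subsection{The proof of the main theorem}

\emph{Step 1: clusters are rare.} Put $\vartheta=\frac N2r_1^{5/2}$. Since $g$ is bounded, $\sup_v\int|v-w|^{-5/2}g(w)\dd w\le C$. Following Hoeffding \cite{Hoe}, write $J$ as an average over $\theta$ of means of $N/2$ independent terms. Jensen's inequality and the bound $e^x\le1+2x$ on $[0,1]$ give
\[
\int e^{\vartheta J}G_{k+1}\le(1+Cr_1^{5/2})^{N/2}\le e^{C_1\vartheta}.
\]
With $m$ as in Proposition~\ref{prop:step} and $J_0=2C_1+2$, split $\R^{3N}$ into the sets
\[
\mathcal A=\{M_m>K_m(1+t_{k+1})\},\qquad\mathcal B=\{J>J_0\}\setminus\mathcal A,\qquad\mathcal G=(\mathcal A\cup\mathcal B)^c .
\]
On $\mathcal B$, Proposition~\ref{prop:step} gives $\Psi\le C\tau NJ\le\vartheta J/2$, because $\tau\le r_1^3$ and $r_1$ is small. Therefore
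\begin{equation}\label{eq:B}
\int_{\mathcal B}\widehat G\le\int_{J>J_0}e^{\vartheta J/2}G_{k+1}\le e^{-\vartheta}.
\end{equation}
On $\mathcal G$, the same proposition gives, for some constant $C_2$,
\begin{equation}\label{eq:G}
\Psi\le\eta_k(N\eps+Z),\qquad\eta_k:=C_2\tau(1+t_k)^{-2}.
\end{equation}
We have $\eta_k\le1/2$ and $\sum_k\eta_k\le2C_2$.

\emph{Step 2: propagation of an $L^p$ norm.} Define $\widetilde F_0=F_0$ and $\widetilde F_{k+1}=\pi_k\sP\widetilde F_k$, where $\pi_k=1$ on $\mathcal G$ and $\pi_k=e^{-\Psi_+}$ elsewhere. Then $0\le\widetilde F_k\le F_k$. Put
\[
\alpha_0=\tfrac12,\qquad\alpha_{k+1}=(1-\eta_k)\alpha_k,\qquad p_k=\frac1{1-\alpha_k},\qquad\cN_k=\bigl\|\widetilde F_kG_k^{-\alpha_k}\bigr\|_{L^{p_k}}.
\]
Then $\alpha_k\ge\alpha_*$ for a constant $\alpha_*>0$. Also $\cN_k^{p_k}=\int\widetilde F_k^{p_k}G_k^{1-p_k}$ and $\cN_0=1$. Lemma~\ref{lem:contr} says that
\begin{equation}\label{eq:contr}
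\bigl\|(\sP\widetilde F_k)\widehat G^{-\alpha_k}\bigr\|_{L^{p_k}}\le\cN_k .
\end{equation}
Define $\ell$ by $1/\ell=1/p_{k+1}-1/p_k=\alpha_k\eta_k$. H\"older's inequality gives
\[
\cN_{k+1}\le\cN_k\bigl\|\pi_k\widehat G^{\alpha_k}G_{k+1}^{-\alpha_{k+1}}\bigr\|_{L^\ell}
=\cN_k\Bigl(\int\pi_k^\ell\,e^{\Psi/\eta_k}G_{k+1}\Bigr)^{\alpha_k-\alpha_{k+1}}.
\]
Outside $\mathcal G$ we have $\pi_k^\ell e^{\Psi/\eta_k}\le1$, since $\ell\ge1/\eta_k$. By \eqref{eq:G}, the integral is at most $1+2e^{N\eps}$. The exponents telescope and $N\eps\ge1$, so
\begin{equation}\label{eq:Lp}
\cN_k\le e^{2N\eps}\qquad(k\le n_*).
\end{equation}

\emph{Step 3: the removed mass.} Since $J\le N$, the mass removed at step $k$ satisfies
\[
\int(1-\pi_k)\sP\widetilde F_k\le\int_{\mathcal A\cup\mathcal B}\Psi_+\,\sP\widetilde F_k\le C\tau N^2\int_{\mathcal A\cup\mathcal B}M_m\,\sP\widetilde F_k .
\]
On $\mathcal A$ we use $\sP\widetilde F_k\le F_{k+1}$, Proposition~\ref{prop:moments} and \eqref{eq:crude}. On $\mathcal B$ we have $M_m\le C(\log N)^4$. Moreover, H\"older's inequality with \eqref{eq:B}, \eqref{eq:contr} and \eqref{eq:Lp} gives
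\[
\int_{\mathcal B}\sP\widetilde F_k\le\cN_k\Bigl(\int_{\mathcal B}\widehat G\Bigr)^{\alpha_k}\le e^{2N\eps-\alpha_*\vartheta}\le e^{-cN^{1/6}}.
\]
Here we used $2\vartheta\ge N\eps^{5/6}\ge N^{1/6}$ and the smallness of $\eps$. So each step removes at most $C\tau N^{-3}$, and
\begin{equation}\label{eq:mass}
\int(F_k-\widetilde F_k)\le CN^{-2}\qquad(k\le n_*).
\end{equation}

\emph{Step 4: the entropy for $k\le n_*$.} By \eqref{eq:mass}, the set $\{F_k>2\widetilde F_k\}$ has $F_k$-measure at most $CN^{-2}$. By \eqref{eq:trivial} and the Cauchy--Schwarz inequality, it contributes at most $C$ to $\cH(F_k\mid G_k)$. By Jensen's inequality, its complement contributes at most
\[
2\int\widetilde F_k\log_+\frac{2\widetilde F_k}{G_k}\le2\log2+\frac2{p_k-1}\log\bigl(1+\cN_k^{p_k}\bigr)\le CN\eps .
\]
This proves the theorem for $k\le n_*$.

\emph{Step 5: the entropy for $k>n_*$.} For densities $a,b$ on $\R^3$ and $\sigma>0$, inequality \eqref{eq:DV} gives
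\begin{equation}\label{eq:triangle}
\cH(F\mid b^{\otimes N})\le\Bigl(1+\frac1\sigma\Bigr)\cH(F\mid a^{\otimes N})+\frac N\sigma\log\int a\,(a/b)^\sigma .
\end{equation}
Let $\{a,b\}=\{f(t),\mu\}$ with $t\ge t_{n_*}$. By \eqref{eq:gauss}, $|\log(a/b)|\le C\br v^2$. For a small fixed $\sigma\le1$, we get
\[
\int a\,(a/b)^\sigma-1\le\int(a-b)_+(a/b)^\sigma\le C\|a-b\|_{L^1}^{1/2}\le C\eps .
\]
Since $\sP$ preserves $\mu^{\otimes N}$, the sequence $\cH(F_k\mid\mu^{\otimes N})$ is nonincreasing. Applying \eqref{eq:triangle} twice gives
\[
\cH(F_k\mid G_k)\le C\cH(F_{n_*}\mid\mu^{\otimes N})+CN\eps\le C\cH(F_{n_*}\mid G_{n_*})+CN\eps\le CN\eps .\qquad\qed
\]

\subsection{The local consistency}\label{sec:local}

It remains to prove Proposition~\ref{prop:step}. We need two general lemmas. The first bounds a normalized hafnian; for related asymptotics of permanents, see \cite{McC}. It is the source of the order $\tau^2$. Treating each matching separately would give only the order $\tau$.

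\begin{lemma}\label{lem:haf}
There are absolute constants $\epsilon_0$ and $C$ such that, if $x_{ij}=x_{ji}$ and $|x_{ij}|\le\epsilon\le\epsilon_0$, then
\[
\log\E_\theta\prod_{\{i,j\}\in\theta}(1+x_{ij})\le\frac1{N-1}\sum_{i<j}x_{ij}+C\epsilon^2\log N .
\]
\end{lemma}

\begin{proof}
Let $I$ be a set of labels of even size $n$. Let $h(I)$ be the mean of the product over a uniform matching of $I$. Let $\bar x$ be the mean of $x_{ij}$ over the pairs in $I$, and put $\Phi(I)=n\bar x/2$. We show by induction that
\[
\log h(I)\le\Phi(I)+C\epsilon^2\sum_{l=3}^n\frac1l .
\]
This is clear for $n=2$. For $n\ge4$ put
\[
a_i=\frac1{n-2}\sum_{j\in I\setminus\{i\}}(x_{ij}-\bar x),\qquad b_{ij}=\bar x+a_i+a_j,\qquad y_{ij}=x_{ij}-b_{ij}.
\]
Then $\sum_ia_i=0$, the rows of $y$ sum to zero, and $b,y=O(\epsilon)$. For a uniform pair $\{i,j\}\subset I$ we thus have $\E y=\E(yb)=0$. Summing $x$ over the pairs disjoint from $\{i,j\}$ gives
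\[
\Phi(I\setminus\{i,j\})=\Phi(I)-b_{ij}+\frac{y_{ij}}{n-3}.
\]
Since $h(I)=\E[(1+x_{ij})h(I\setminus\{i,j\})]$, it suffices to prove that
\[
\E\bigl[(1+b+y)e^{-b}e^{y/(n-3)}\bigr]\le1+C\epsilon^2/n .
\]
As $\E y=0$, dropping the factor $e^{y/(n-3)}$ changes the left-hand side by $O(\epsilon^2/n)$. Finally,
\[
(1+b+y)e^{-b}=1+y-yb-\tfrac12b^2+O(\epsilon b^2),
\]
and this has mean at most $1$ when $\epsilon$ is small.
\end{proof}

The second lemma is a self-normalized bound for $U$-statistics. Its proof is a standard symmetrization; see \cite[Chapter~3]{dlPG}.

\begin{lemma}\label{lem:U}
Let $X_1,\dots,X_N$ be independent with density $g$, and let $\psi\in L^2(g\otimes g)$ be symmetric. Put $\psi_1(v)=\int\psi(v,w)g(w)\dd w$, $\psi_0=\int\psi_1g$, and
\begin{align*}
B_1^2&=\frac1N\sum_i\psi_1(X_i)^2+\int\psi_1^2g,\\
B_2^2&=\frac1{N^2}\sum_{i<j}\psi(X_i,X_j)^2+\frac1N\sum_i\int\psi(X_i,w)^2g(w)\dd w+\iint\psi^2\,g\otimes g .
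\end{align*}
There is a function $Z\ge0$ of $X=(X_i)_i$ with $\E e^Z\le2$ such that, for an absolute constant $C$,
\[
\frac1{N-1}\sum_{i<j}\psi(X_i,X_j)\le\frac N2\psi_0+CB_1\sqrt{NZ}+CB_2Z .
\]
\end{lemma}

\begin{proof}
Let $X'$ be an independent copy of $X$. Put $D_i=\psi_1(X_i)-\psi_1(X_i')$ and
\[
D_{ij}=\psi(X_i,X_j)-\psi(X_i',X_j)-\psi(X_i,X_j')+\psi(X_i',X_j').
\]
Let $S_1=\sum_iD_i$ and $S_2=\sum_{i<j}D_{ij}$, and let $Q_1,Q_2$ be the corresponding sums of squares. The left-hand side of the claim equals
\[
\frac N2\psi_0+\E[S_1\mid X]+\frac{\E[S_2\mid X]}{N-1}.
\]
Exchanging $X_i$ and $X_i'$ preserves the joint law, fixes $Q_1$ and $Q_2$, and changes the sign of each $D$ that contains the index $i$. Performing these exchanges at random turns $S_l$ into a Rademacher chaos of degree $l$. The Khintchine--Bonami inequality gives $\|S_l/\sqrt{Q_l}\|_{L^p}\le(p-1)^{l/2}$ for $p\ge2$, with the convention $0/0=0$. The same bound holds for $Z_l=\E[S_l^2/Q_l\mid X]^{1/2}$, and
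\[
|\E[S_l\mid X]|\le Z_l\,\E[Q_l\mid X]^{1/2}\le CZ_lN^{l/2}B_l .
\]
Take $Z=c(Z_1^2+Z_2)$ with a small absolute constant $c$.
\end{proof}

We now estimate $\kappa=\widehat g/(g\otimes g)$. In the rest of this section the exponent $m$ may increase from line to line.

\begin{lemma}\label{lem:kappa}
There is $m_1\ge1$ such that
\begin{equation}\label{eq:kappa}
|\log\kappa|\le C\delta\tau(\rho+r_1)^{-1}\br Y^{m_1}.
\end{equation}
Put $R=\tau^{-1/(12m_1)}$, $B=\{\br v\le R\}$ and $\psi=\tau^{-1}(\kappa-1)\one_{B\times B}$. Then, in the notation of Lemma~\ref{lem:U},
\begin{equation}\label{eq:psi01}
\psi_0\le C\delta\eps,\qquad|\psi_1(v)|\le C\delta\sqrt\eps\,\br v^m .
\end{equation}
\end{lemma}

\begin{proof}
Recall that $f\otimes f=(\mu\otimes\mu)e^U$. By \eqref{eq:even} and \eqref{eq:logder}, for $0\le i\le2$,
\begin{equation}\label{eq:ang}
|\nabla_e^j\nabla_{\bar v}^iU|\le C\delta\rho^2\br Y^m\quad(1\le j\le4),\qquad
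|\nabla_{\bar v}^i\Delta_e^j(f\otimes f)|\le C\delta\rho^2\br Y^mf\otimes f\quad(j=1,2).
\end{equation}
The second bound holds because each term in its expansion contains an angular derivative of $U$.

\emph{Pointwise bounds.} For $0\le\sigma\le\tau$, the maximum principle on the sphere gives
\[
\Bigl|\log\frac{T_\sigma(f\otimes f)}{f\otimes f}\Bigr|\le\min\Bigl\{s\bigl\|\Delta_eU+|\nabla_eU|^2\bigr\|_\infty,\ \osc U\Bigr\}\le C\delta\min(s,1)\rho^2\br Y^m .
\]
Since $\gamma\ge-3$, we have $\min(s,1)\rho^2\le C\tau(\rho+\tau^{1/3})^{-1}\br Y^4$. When $\rho>r$ we may replace $\tau^{1/3}$ by $r_1$. When $\rho\le r$,
\[
s\|\nabla_eU\|_\infty^2\le C\delta\tau\rho^{\gamma+4}\br Y^m\le C\delta\tau\br Y^m .
\]
Also $|\log(f(t_k+\sigma)/f)|\le C\delta\tau\br v^m$. Choose $m_1$ so that each of these three quantities is bounded by the right-hand side of \eqref{eq:kappa}. This proves \eqref{eq:kappa}. Since $r_1\ge\tau^{1/3}$, all three are at most $C\delta\tau^{7/12}$ when $\br Y\le2R$. In particular,
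\begin{equation}\label{eq:psi}
|\psi|\le C\delta(\rho+r_1)^{-1}\br Y^{m_1},\qquad|\tau\psi|\le C\delta\tau^{7/12}.
\end{equation}

\emph{The mean.} The operator $T_\tau$ preserves the mass of each sphere. Hence $\iint_{B\times B}\widehat g\le1+C\delta\tau r^3$. By \eqref{eq:gauss}, $\int_{B^c}g\le C\tau^4\le C\delta\tau^3$. So $\tau\psi_0\le C\delta\tau(r^3+\tau^2)$, which is the first bound in \eqref{eq:psi01}.

\emph{The marginal.} If $\br v>R-1$, then \eqref{eq:psi} gives $|\psi_1(v)|\le C\delta\br v^{m_1}\le C\delta\tau\br v^{13m_1}$. So let $\br v\le R-1$. Then $f(v)$ is comparable to $g(v)$, and
\[
\tau g(v)\psi_1(v)=\int_B\widehat g\dd w-g(v)\int_Bg .
\]
Write $\widehat g=(1+\tau L)(f\otimes f)+\mathcal R$. The Landau equation, Taylor's formula in time and the Gaussian tail of $f$ give
\[
\int_B(1+\tau L)(f\otimes f)\dd w=g(v)\int_Bg+O\bigl(\delta\tau^2\br v^mf(v)\bigr).
\]
For $\rho\le r$ we have $|\mathcal R|\le C\delta\tau\rho^{-1}\br Y^mf\otimes f$, so this region contributes $O(\delta\tau r^2\br v^mf(v))$ to $\int_B\mathcal R\dd w$. For $\rho>r$,
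\[
\mathcal R=\int_0^\tau(\tau-\sigma)\Phi_\sigma\dd\sigma,\qquad\Phi_\sigma=T_\sigma L^2(f\otimes f).
\]
The derivative $\nabla_{\bar v}$ commutes with $T_\sigma$. By \eqref{eq:ang} and the pointwise bounds above,
\begin{equation}\label{eq:Phi}
|\nabla_{\bar v}^i\Phi_\sigma|\le C\delta\rho^{2\gamma+2}\br Y^mf\otimes f\qquad(i\le2,\ \rho>r,\ \br Y\le2R).
\end{equation}
For $\gamma=-3$ this bound is not integrable near $w=v$, and we need a cancellation. By \eqref{eq:logder}, there is a radius $\rho_v=\br v^{-m}$ such that $f$ varies by a bounded factor on the ball $|w-v|\le\rho_v$. This ball lies in $B$. The function $\Phi_\sigma(\bar v,\rho,e)$ is even in $e$ and has mean zero in $e$. At fixed $v$ we have $\bar v=v-\rho e/2$. In the Taylor expansion about $\bar v=v$, the terms of order zero and one therefore integrate to zero over $e$. For $r<\rho\le\rho_v$ we obtain
\[
\Bigl|\int_{\mathbb S^2}\Phi_\sigma\bigl(v-\tfrac\rho2e,\rho,e\bigr)\dd e\Bigr|\le C\delta\rho^{2\gamma+4}\br v^mf(v).
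\]
This is integrable against $\rho^2\dd\rho$, because $2\gamma+6\ge0$. For $\rho>\rho_v$ we use \eqref{eq:Phi} directly, at the cost of a power of $\br v$. Altogether,
\[
|\psi_1(v)|\le C\delta(\tau+r^2)\br v^m\le C\delta\sqrt\eps\,\br v^m .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
Outside $B\times B$, inequality \eqref{eq:kappa} gives $\log\kappa\le C\delta\br Y^{m_1}\le C\delta\tau^3\br Y^{37m_1}$. So everywhere
\[
\kappa\le(1+\tau\psi)\exp\bigl(C\delta\tau^3(\br v^m+\br w^m)\bigr).
\]
Now $e^\Psi=\E_\theta\prod_{\{i,j\}\in\theta}\kappa(v_i,v_j)$. We apply Lemma~\ref{lem:haf} with $\epsilon=C\delta\tau^{7/12}$. Since $\log N\le N\tau^2+2\log(1/\tau)$, we have $\epsilon^2\log N\le C\delta\tau N\eps$. Hence
\begin{equation}\label{eq:PsiU}
\Psi\le\frac\tau{N-1}\sum_{i<j}\psi(v_i,v_j)+C\delta\tau N\eps M_m .
\end{equation}
By \eqref{eq:psi} and Young's inequality, both $|\psi|/\delta$ and $\psi^2/\delta^2$ are at most $C(\rho+r_1)^{-5/2}+C\br Y^{10m_1}$. The bound on $|\psi|$ gives $\Psi\le C\delta\tau N(J+M_m)$. The bound on $\psi^2$ gives $B_2^2\le C\delta^2(J+M_m)$, and \eqref{eq:psi01} gives $B_1^2\le C\delta^2\eps M_m$. Since $M_m\ge1$ and $\sqrt{N\eps Z}\le N\eps+Z$, Lemma~\ref{lem:U} and \eqref{eq:PsiU} yield $\Psi\le C\delta\tau(J+M_m)(N\eps+Z)$.
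\end{proof}

\section{Wasserstein bounds, Kac's system and sharpness}\label{sec:cons}

We use three standard facts about the transport inequalities $T_p(K)$, that is, $W_p^2(\cdot,\nu)\le K\cH(\cdot\mid\nu)$; see the survey \cite{GL}. A finite Gaussian moment implies $T_1$. If $\nu$ satisfies $T_1(K)$, then under $\nu^{\otimes N}$ a function that is $N^{-1}$-Lipschitz in each variable is sub-Gaussian with variance parameter $CK/N$. A log-Sobolev inequality implies $T_2$, which tensorizes with the same constant.

\begin{proof}[Proof of Corollary~\ref{cor:W}]
(a) The first bound follows from the superadditivity of relative entropy with respect to a product measure. For fixed $k$ and $\tau$, the backward collision tree of one particle has $2^k$ distinct leaves with probability tending to one as $N\to\infty$. So $F_k^{(1)}\to f_k$ in $L^1$, and the second bound follows by lower semicontinuity.

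(b) and (c). Let $\Phi$ denote either $\int\varphi\dd f_k^N$ or $W_1(f_k^N,f(t_k))$, viewed as a function on $\R^{3N}$. Put $\bar\Phi=\int\Phi G_k$. In both cases \eqref{eq:gauss} implies that $\Phi$ is sub-Gaussian under $G_k$, with $\int e^{cN(\Phi-\bar\Phi)^2}G_k\le2$. By \eqref{eq:DV} and Theorem~\ref{thm:main}, $\E(\Phi-\bar\Phi)^2\le C\eps$. In the second case $\bar\Phi\le CN^{-1/3}$ by \cite[Theorem~1]{FG15}.

(d) Write $f=f(t_k)$. By the tensorized $T_2$ inequality, the particles can be coupled to an i.i.d.\ sample from $f$ whose empirical measure $\nu$ satisfies $\E W_2^2(f_k^N,\nu)\le C\eps$. It remains to show that $\E W_2^2(\nu,f)\le CN^{-2/3}$. For a finite partition $\mathcal P$ put $\nu^{\mathcal P}=\sum_{Q\in\mathcal P}\nu(Q)f(\cdot\mid Q)$. The relative entropy is at most the $\chi^2$ divergence, so $T_2(K)$ gives
\begin{equation}\label{eq:part}
\E W_2^2(\nu^{\mathcal P},f)\le K\,\#\mathcal P/N .
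\end{equation}

First consider $n$ independent points with law $f(\cdot\mid Q)$, where $Q$ is a cube of side $\ell$ on which $f$ varies by a bounded factor. By the Holley--Stroock perturbation lemma, the conditional law on a subcube of side $2^{-j}\ell$ satisfies $T_2(C4^{-j}\ell^2)$. Apply \eqref{eq:part} in each of the $8^j$ dyadic subcubes, given the number of points in it. The mean squared cost of passing from generation $j$ to generation $j+1$ is then at most $C2^j\ell^2/n$. Stop when $8^j$ is comparable to $n$; the remaining cost is at most $C4^{-j}\ell^2$. By Minkowski's inequality, the mean squared error in $Q$ is at most $C\ell^2n^{-2/3}$.

Now take $R=C\sqrt{\log N}$, so that $\int_{|v|>R}|v|^2f\le1/N$. By \eqref{eq:logder}, we can tile $[-R,R]^3$ with such cubes, of a common side $\ell$ comparable to a negative power of $R$. Let $\mathcal P$ consist of these cubes and the exterior region. Then \eqref{eq:part} is at most $(\log N)^C/N$. Conditioning on the number of points in each cube gives
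\[
\E W_2^2(\nu,\nu^{\mathcal P})\le\frac4N+CN^{-2/3}\sum_Q\ell^2\Bigl(\int_Qf\Bigr)^{1/3}\le\frac4N+CN^{-2/3}\int f^{1/3}\le CN^{-2/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kac}]
For a fixed matching, the operators $L_{ij}$, $\{i,j\}\in\theta$, commute. By the spectral theorem, the quadratic forms of $\tau^{-1}(1-\sP)$ increase, as $\tau\downarrow0$, to the sum of the Dirichlet forms of the operators $(N-1)^{-1}L_{ij}$. Monotone convergence of forms \cite{Simon} gives strong resolvent convergence. Chernoff's theorem \cite{Chernoff} then shows that, with $\tau=t'/n$ and $t'=(1-1/N)t$, the densities $F_n$ converge in $L^2$ to $F^{\rm Kac}(t)$. Theorem~\ref{thm:main} and lower semicontinuity give $\cH(F^{\rm Kac}(t)\mid f(t')^{\otimes N})\le C$.

To pass from $t'$ to $t$, use \eqref{eq:triangle} with $a=f(t')$ and $b=f(t)$. By Proposition~\ref{prop:pde}, $|\log(a/b)|\le C\min\{\br v^2,\br v^m/N\}$. So $\int a(a/b)^\sigma\le1+C/N$ for a small fixed $\sigma$.
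\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Both particle systems conserve $N^{-1/2}\sum_iv_i$. Its law $\nu$ is thus constant in time and has covariance $\Sigma_0$. Under $f(t)^{\otimes N}$, the law of this variable tends to $\mu$ as $t\to\infty$. By data processing and lower semicontinuity, both suprema are at least $\cH(\nu\mid\mu)\ge-\frac12\log\det\Sigma_0$. This number is positive because $\tr\Sigma_0=3$ and $\Sigma_0\ne I$.

Let $\gamma=0$, $S=\Sigma_0-I$ and $\varphi(v)=v\cdot Sv$. Then $\varphi\oplus\varphi=2\varphi(\bar v)+\frac12\varphi(v-w)$, and $\varphi(v-w)$ is an eigenfunction of $L$ with eigenvalue $-24$. It follows that $\int\varphi f(t)=e^{-12t}|S|^2$, and that
\[
\E\int\varphi\dd f_k^N=\frac{|S|^2}N+\frac{N-1}N\Bigl(1-\frac{N(1-e^{-24\tau})}{2(N-1)}\Bigr)^k|S|^2 .
\]
For $k=\lceil1/\tau\rceil$, the last expression equals $e^{-12t_k}\cosh^k(12\tau)|S|^2+O(1/N)$. It therefore exceeds $\int\varphi f(t_k)$ by at least $c\tau-C/N$. Apply \eqref{eq:DV} to $\phi=c'\tau\sum_i(\varphi(v_i)-\int\varphi f(t_k))$ with $c'$ small. This gives $\cH(F_k\mid G_k)\ge cN\tau^2-C$. Together with the first lower bound, this proves the claim.
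\end{proof}

\appendix
\section{Bounds for the Landau solution}\label{app}

We prove Proposition~\ref{prop:pde}. For $\gamma=-3$, linear growth of moments and stretched exponential relaxation were proved in \cite{CDH}, and uniform Gaussian and logarithmic bounds up to order two in \cite{FW2}. We follow similar lines for all $\gamma$. Write
\[
\partial_tf=\nabla\cdot(a\nabla f-bf)=a:\nabla^2f+\bar cf,\qquad a=A*f,\qquad b=\nabla\cdot a .
\]
Here $\bar c=2(\gamma+3)|\cdot|^\gamma*f$ if $\gamma>-3$, and $\bar c=8\pi f$ if $\gamma=-3$. Put $H(t)=\cH(f(t)\mid\mu)$. Then $H'=-D_\gamma$, where $D_\gamma=2\iint\rho^\gamma|\nabla_eU|^2f\otimes f$ and $U=u\oplus u$. We use the following known results.
\begin{itemize}
\item There is a unique global classical solution. It is positive, it lies in the Schwartz class for $t>0$, and it attains $f_0$ continuously. Its moments are bounded locally in time, and its Fisher information is nonincreasing \cite[Theorem~1.2 and Section~2]{GS}.
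\item One has $a\ge c\br v^\gamma I$, with $c$ depending only on the mass, the energy and an upper bound for the entropy \cite[Proposition~4]{DV1}, \cite[Lemma~3.1]{Sil}.
\item One has $D_0\ge cH$, with the same dependence of $c$. This is \cite[Theorem~1]{DV2} combined with the Gaussian log-Sobolev inequality.
\item If $\gamma\in(0,1]$, then $\|f(t)-\mu\|_{L^1}\le Ce^{-ct}$ \cite[Theorem~1.1]{Car}.
\end{itemize}
We call a quantity \emph{tame} if it is bounded by $C\br v^m$ for some $C$ and $m$, uniformly in $t\ge0$. H\"older norms are parabolic and are taken on $[t,t+1]\times B_1(v)$.

\emph{Step 1: polynomial moments.} Let $M_m(t)=\int\br v^mf(t)$, so that $M_m'=\frac12\iint(L\Xi)f\otimes f$. Let $\tau\to0$ in Lemma~\ref{lem:povzner}. With $\omega=\br v^\gamma$, the quantity $\beta(v,w)+\beta(w,v)$ bounds $L\Xi$ on pairs that are not close, and it bounds $4\rho^\gamma|\nabla_e\Xi|^2/\lambda$ on close pairs. Integration by parts on the close spheres and Young's inequality give
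\[
\iint_{\rm close}(L\Xi)f\otimes f\le2\lambda D_\gamma+\lambda^{-1}\iint_{\rm close}4\rho^\gamma|\nabla_e\Xi|^2f\otimes f .
\]
As in \eqref{eq:drift}, we get $M_m'\le C$ if $\gamma\ge-2$. If $\gamma<-2$, we get $M_m'\le C+\lambda D_\gamma$ as long as $M_{m/2}^2\le c_0\lambda$. We have $\int_0^\infty D_\gamma\le H(0)$ and $M_{m/2}^2\le4M_{m-2}$. Induction on $m$, with $\lambda=C(1+T)$ on $[0,T]$, yields
\begin{equation}\label{eq:linear}
M_m(t)\le C_m(1+t).
\end{equation}
If $\gamma\ge0$, the same computation gives $M_m'\le C-cM_m$, so all moments are bounded.

\emph{Step 2: all velocity derivatives of $f$, $a$ and $\bar c$ are tame.} By the Sobolev and Hardy inequalities, the bound on the Fisher information controls $\|f\|_{L^3}$ and $\sup_v\int|v-w|^{-2}f(w)\dd w$. So $a$ and $\nabla a$ are tame. Split the kernel $A$ smoothly at $|z|=h\le1$. The inner part contributes $O(h)$ to $a$. By the weak form of the equation and \eqref{eq:even}, the time derivative of the outer part is $h^{-3}$ times a tame quantity. Hence $a$ has a tame H\"older norm in $(t,v)$.

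Given $(t,v)$, make the linear change of variables that turns $a(t,v)$ into $I$. Then rescale a backward cylinder of radius $c\br v^{-m}$ to unit size. For $m$ large, the new coefficients are uniformly elliptic and uniformly H\"older continuous, and the new drift is bounded. So the local De Giorgi--Nash--Moser, $W^{2,p}$ and Schauder estimates \cite{LSU} hold with tame constants, both in the interior and up to $t=0$.

The first of these estimates gives a tame H\"older norm for $f$. Now split the kernels of $a$ and $\bar c$ at $|z|=1$. The inner parts inherit the local regularity of $f$. The outer parts are smooth in $v$ and Lipschitz in $t$, with tame bounds. Differentiating the equation and iterating the Schauder estimate gives tame H\"older norms for all the derivatives in question.

\emph{Step 3: a Gaussian moment.} Let $\sigma>0$ be small, and let $\phi$ be a Taylor polynomial at $0$ of $x\mapsto e^{\sigma x}$. Then $0\le\phi''\le\sigma\phi'$ on $[0,\infty)$. With $z=v-w$ we have $v\cdot A(z)v\le|z|^{\gamma+2}|w|^2$. The weak form of the equation gives
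\[
\frac{\mathrm d}{\mathrm dt}\int\phi(|v|^2)f\le4\int\phi'(|v|^2)fK,\qquad
K(v)=\int|z|^{\gamma+1}\bigl((\sigma|w|^2-1)|z|+2|w|\bigr)f(w)\dd w .
\]
For small $\sigma$ and large $|v|$, the region $|w|\le|v|/2$ contributes at most $-c|v|^{\gamma+2}$ to $K$. The remaining region contributes at most $C_n(1+t)\br v^{-n}$ for every $n$. To see this, use the tame bound on $f$ where $|z|$ is smaller than a large negative power of $\br v$, and use \eqref{eq:linear} elsewhere. So, for every $\epsilon>0$, we have $K\le0$ when $|v|\ge C_\epsilon(1+t)^\epsilon$. Also $K/(1+t)$ is tame. Letting the degree of $\phi$ tend to infinity, we obtain
\begin{equation}\label{eq:gmom}
\int e^{\sigma|v|^2}f(t)\le Ce^{t^{1/4}}.
\end{equation}

\emph{Step 4: relaxation.} Let $\gamma\le0$. For a nonnegative function, $|\nabla f|^2/f$ is bounded at $v$ by a constant times the $C^2$ norm of $f$ on $B_1(v)$. Interpolating between Step 2 and \eqref{eq:gmom} therefore gives $f+|\nabla f|^2/f\le Ce^{t^{1/4}}e^{-c|v|^2}$. So the region $\rho>R$ contributes at most $Ce^{t^{1/4}}e^{-cR^2}$ to $D_0$. With $R=(1+t)^{1/5}$, we get
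\[
-H'=D_\gamma\ge R^\gamma\bigl(D_0-Ce^{t^{1/4}}e^{-cR^2}\bigr)\ge c(1+t)^{-3/5}H-Ce^{-ct^{2/5}}.
\]
Hence $H(t)\le Ce^{-ct^{2/5}}$. Pinsker's inequality gives the $L^1$ bound in \eqref{eq:gauss}. For $\gamma>0$ that bound was quoted above.

\emph{Step 5: Gaussian bounds.} By the Cauchy--Schwarz inequality, Step 4 and \eqref{eq:gmom}, the integral $\int e^{\sigma|v|^2/2}|f-\mu|$ is bounded in time. Since $\nabla f$ is tame, the upper bound in \eqref{eq:gauss} follows. It implies $\tr a\le C\br v^{\gamma+2}$.

The function $f$ is positive and continuous, and it converges to $\mu$ locally uniformly. So $f\ge c$ on $\{|v|\le1\}$ for all $t$. On $\{|v|\ge1\}$, for $\lambda$ large,
\[
a:\nabla^2e^{-\lambda|v|^2}=(4\lambda^2\,v\cdot av-2\lambda\tr a)\,e^{-\lambda|v|^2}\ge0 .
\]
Since $\bar c\ge0$, the maximum principle gives $f\ge ce^{-\lambda|v|^2}$.

\emph{Step 6: logarithmic derivatives.} We use Bernstein's method, in the manner of \cite{Ham,SZ}. The function $h=1+\log(\sup f/f)\ge1$ is tame, and $y=\log h$ satisfies
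\[
\partial_ty=a:\nabla^2y+(1-h)\nabla y\cdot a\nabla y-\bar c/h .
\]
Put $q=|\nabla y|^2$. Differentiating the equation produces the two good terms $-2\sum_l\nabla\partial_ly\cdot a\nabla\partial_ly$ and $-2hq\,\nabla y\cdot a\nabla y$. By Young's inequality, there is a tame $\Theta\ge1$ such that
\[
(\partial_t-a:\nabla^2)q\le-\Theta^{-1}q^2+\Theta\bigl(1+\sqrt q\,|\nabla q|\bigr).
\]
Let $\chi$ be a cutoff function for $B_1(v)$, and enlarge $\Theta$ to a constant on this ball that also bounds $|a|$. Suppose that $X=\chi^2q$ attains a positive maximum over $[0,T]\times B_1(v)$ at a positive time. At that point $\chi\nabla q=-2q\nabla\chi$, and we get
\[
\Theta^{-1}X^2\le C\Theta(1+X+X^{3/2}).
\]
Hence $X\le C\Theta^4$. At $t=0$, $q$ is tame by assumption. So $\nabla\log f=-h\nabla y$ is tame.

Now $\partial_t\log f-a:\nabla^2\log f=\nabla\log f\cdot a\nabla\log f+\bar c$ has a tame right-hand side. The $W^{2,p}$ and Schauder estimates of Step 2 show that all velocity derivatives of $\log f$ are tame. By the equation and the Gaussian upper bound, so are all mixed derivatives in $(t,v)$.

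It remains to obtain the decay in \eqref{eq:logder}. If $\br v\ge t^{1/7}$, then $(1+t)^3\le C\br v^{21}$, and the tame bounds suffice. If $\br v\le t^{1/7}$, then on $[t,t+1]\times B_1(v)$ we have $\mu\ge ce^{-t^{2/7}}$. By interpolation, $|f-\mu|\le Ce^{-ct^{1/3}}$ there, and hence $|u|\le Ce^{-ct^{1/3}}$. Interpolating with the tame bounds on the derivatives of order seven gives \eqref{eq:logder}. \qed

\begin{thebibliography}{99}\small
\bibitem{BN} A.~V. Bobylev and K.~Nanbu. Theory of collision algorithms for gases and plasmas based on the Boltzmann equation and the Landau--Fokker--Planck equation. \emph{Phys. Rev. E} 61 (2000), 4576--4586.
\bibitem{Car} K.~Carrapatoso. Exponential convergence to equilibrium for the homogeneous Landau equation with hard potentials. \emph{Bull. Sci. Math.} 139 (2015), 777--805.
\bibitem{CDH} K.~Carrapatoso, L.~Desvillettes and L.~He. Estimates for the large time behavior of the Landau equation in the Coulomb case. \emph{Arch. Ration. Mech. Anal.} 224 (2017), 381--420.
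\bibitem{CHL} J.~A. Carrillo, R.~Huang and L.~Li. Quantitative convergence of the spherical Brownian motion collisional particle system for the Maxwellian Landau equation. arXiv:2611.28663, 2026.
\bibitem{Chernoff} P.~R. Chernoff. Note on product formulas for operator semigroups. \emph{J. Funct. Anal.} 2 (1968), 238--242.
\bibitem{Davies} E.~B. Davies. Explicit constants for Gaussian upper bounds on heat kernels. \emph{Amer. J. Math.} 109 (1987), 319--333.
\bibitem{dlPG} V.~H. de la Pe\~na and E.~Gin\'e. \emph{Decoupling: From Dependence to Independence}. Springer, 1999.
\bibitem{DV1} L.~Desvillettes and C.~Villani. On the spatially homogeneous Landau equation for hard potentials, I. \emph{Comm. Partial Differential Equations} 25 (2000), 179--259.
\bibitem{DV2} L.~Desvillettes and C.~Villani. On the spatially homogeneous Landau equation for hard potentials, II. \emph{Comm. Partial Differential Equations} 25 (2000), 261--298.
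\bibitem{DL} K.~Du and L.~Li. A collision-oriented interacting particle system for Landau-type equations and the molecular chaos. arXiv:2408.16252, 2024.
\bibitem{DLXY} K.~Du, L.~Li, Y.~Xie and Y.~Yu. A structure-preserving collisional particle method for the Landau kinetic equation. \emph{J. Comput. Phys.} 543 (2025), 114387.
\bibitem{FLW} X.~Feng, C.~Liu and Z.~Wang. Uniform-in-time relative entropy estimates for Kac's approximation of the Landau equation. arXiv:2608.29815, 2026.
\bibitem{FW1} X.~Feng and Z.~Wang. Kac's program for the Landau equation. \emph{Arch. Ration. Mech. Anal.} 250 (2026), 72.
\bibitem{FW2} X.~Feng and Z.~Wang. Quantitative Kac's particle approximation for the Landau equation with Coulomb interactions. arXiv:2612.05077, 2026.
\bibitem{FG15} N.~Fournier and A.~Guillin. On the rate of convergence in Wasserstein distance of the empirical measure. \emph{Probab. Theory Related Fields} 162 (2015), 707--738.
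\bibitem{FG17} N.~Fournier and A.~Guillin. From a Kac-like particle system to the Landau equation for hard potentials and Maxwell molecules. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 50 (2017), 157--199.
\bibitem{GL} N.~Gozlan and C.~L\'eonard. Transport inequalities. A survey. \emph{Markov Process. Related Fields} 16 (2010), 635--736.
\bibitem{GS} N.~Guillen and L.~Silvestre. The Landau equation does not blow up. \emph{Acta Math.} 234 (2025), 315--375.
\bibitem{Ham} R.~S. Hamilton. A matrix Harnack estimate for the heat equation. \emph{Comm. Anal. Geom.} 1 (1993), 113--126.
\bibitem{Hoe} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.} 58 (1963), 13--30.
\bibitem{HJL} Z.~Huang, S.~Jin and L.~Li. Mean field error estimate of the random batch method for large interacting particle system. arXiv:2403.08336, 2024.
\bibitem{JW} P.-E. Jabin and Z.~Wang. Quantitative estimates of propagation of chaos for stochastic systems with $W^{-1,\infty}$ kernels. \emph{Invent. Math.} 214 (2018), 523--591.
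\bibitem{KOV} C.~Kipnis, S.~Olla and S.~R.~S. Varadhan. Hydrodynamics and large deviation for simple exclusion processes. \emph{Comm. Pure Appl. Math.} 42 (1989), 115--137.
\bibitem{LSU} O.~A. Ladyzhenskaya, V.~A. Solonnikov and N.~N. Ural'tseva. \emph{Linear and Quasi-linear Equations of Parabolic Type}. AMS, 1968.
\bibitem{McC} P.~McCullagh. An asymptotic approximation for the permanent of a doubly stochastic matrix. \emph{J. Stat. Comput. Simul.} 84 (2014), 404--414.
\bibitem{Sil} L.~Silvestre. Upper bounds for parabolic equations and the Landau equation. \emph{J. Differential Equations} 262 (2017), 3034--3055.
\bibitem{Simon} B.~Simon. A canonical decomposition for quadratic forms with applications to monotone convergence theorems. \emph{J. Funct. Anal.} 28 (1978), 377--385.
\bibitem{SZ} P.~Souplet and Q.~S. Zhang. Sharp gradient estimate and Yau's Liouville theorem for the heat equation on noncompact manifolds. \emph{Bull. London Math. Soc.} 38 (2006), 1045--1053.
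\bibitem{Tab} C.~Tabary. Propagation of chaos for the Landau equation with very soft and Coulomb potentials. Preprint, 2025.
\bibitem{TA} T.~Takizuka and H.~Abe. A binary collision model for plasma simulation with a particle code. \emph{J. Comput. Phys.} 25 (1977), 205--219.
\end{thebibliography}

\end{document}
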